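\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Oo}{\mathcal O}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}

\title{Fully-Dynamic Minimum Spanning Forest\\ with Optimal Insertion Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present a Las Vegas data structure for maintaining a minimum spanning forest under edge insertions and deletions. An insertion takes $\Oo(\log n)$ and a deletion takes $\Oo(\log^2 n\,(\log\log n)^4)$ expected amortized time. This improves the $\Oo(\log^4n/\log\log n)$ update time of Holm, Rotenberg and Wulff-Nilsen (ESA~'15). Edge weights are only compared, and under this restriction the insertion bound is optimal even if no edge is ever deleted.
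\end{abstract}

\section{Introduction}\label{sec:intro}
When one edge is inserted into or deleted from a weighted graph, at most one edge enters its minimum spanning forest (MSF) and at most one edge leaves it. The fully-dynamic MSF problem asks for a data structure that reports these edges after every update. We take the graph to be simple, to have $n$ vertices, and to start without edges.

If there are only insertions, the dynamic trees of Sleator and Tarjan~\cite{ST83} solve the problem in $\Oo(\log n)$ time per update. Deletions are harder, since they call for the lightest edge across a cut. Frederickson~\cite{Fre85} obtained update time $\Oo(\sqrt m)$ for graphs with $m$ edges, Eppstein et al.~\cite{EGIN97} obtained $\Oo(\sqrt n)$, and Henzinger and King~\cite{HK01} obtained $\Oo(n^{1/3}\log n)$ amortized. The first polylogarithmic bound was the $\Oo(\log^4n)$ amortized time of Holm, de Lichtenberg and Thorup~\cite{HLT01}. Holm, Rotenberg and Wulff-Nilsen~\cite{HRW15} lowered it to $\Oo(\log^4n/\log\log n)$ expected amortized time, which is the best published bound that we know of.

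We show that any sequence of $I$ insertions and $D$ deletions can be processed in expected time
\[
  \Oo\bigl(n+I\log n+D\log^2n\,(\log\log n)^4\bigr).
\]
Thus an insertion costs no more than it does in the insertions-only problem, and a deletion becomes cheaper by almost two logarithmic factors; see Table~\ref{tab:bounds}. Short-lived edges are cheaper still. Deleting an edge that was inserted $\Delta$ updates earlier costs $\Oo(\log n\log(2\Delta)(\log\log n)^4)$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
 & Insertion & Deletion & Type\\
\hline
\cite{HLT01} & $\Oo(\log^3n)$ & $\Oo(\log^4n)$ & Deterministic\\
\hline
\cite{HRW15} & $\Oo(\log^3n/\log\log n)$ & $\Oo(\log^4n/\log\log n)$ & Las Vegas\\
\hline
Theorem~\ref{thm:main} & $\Oo(\log n)$ & $\Oo(\log^2n\,(\log\log n)^4)$ & Las Vegas\\
\hline
\end{tabular}
\caption{Amortized update times. The first two insertion bounds are the amounts that the proof of \cite[Lemma~1]{HRW15} charges to an insertion.}
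\label{tab:bounds}
\end{table}

We work on a Word-RAM with $\Oo(\log n)$-bit words and access to random words. Weights are only compared, and ties are broken by insertion time. The MSF is therefore unique. Since the data structure never errs, its answers reveal nothing about its random choices, and the bounds also hold when updates depend on earlier answers.

No structure that only compares weights can have insertion time $o(\log n)$, by a known reduction from sorting (see, e.g.,~\cite{BB26}). Place $k$ keys on the edges of a path. Join the two ends through a new vertex, using two edges lighter than all keys. The largest key leaves the MSF, which is again a path. Repeating this sorts the keys with $3k$ insertions in all. We do not know whether our deletion bound is close to optimal. The known lower bound per operation is $\Omega(\log n)$~\cite{PD06}, and we leave this gap open.

\subsection{Related Work}
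Eppstein~\cite{Epp94} achieved $\Oo(\log n)$ time per update when the whole update sequence is known in advance. For fully-dynamic connectivity, Huang et al.~\cite{HHKPT23} achieved $\Oo(\log n(\log\log n)^2)$ expected amortized time. The worst-case update time for MSF was brought polynomially below $\sqrt n$ by Wulff-Nilsen~\cite{WN17}, to $n^{o(1)}$ by Nanongkai, Saranurak and Wulff-Nilsen~\cite{NSW17}, and recently to polylogarithmic by Meierhans, Probst Gutenberg and Yeh~\cite{MPY26}. The last paper maintains a sparse superset of the MSF of a graph under deletions, using expander decompositions. Our \emph{filters} are objects of the same kind. We construct them differently, because we cannot afford a polylogarithmic overhead per edge.

Thorup~\cite{Tho99} and Aamand et al.~\cite{AKLPRT23} speed up decremental connectivity in dense graphs by running a slow data structure on a sparse random sample. We do the same. As explained in~\cite{AKLPRT23}, the bottleneck of this approach is to list the edges between the two sides when a component of the sample splits. They arrange that only cuts of polylogarithmic size need to be listed, whereas we list cuts of any size. Other techniques that we borrow are credited where they are used.

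\subsection{Idea and paper outline}
The structures of~\cite{HLT01,HRW15} distribute the non-tree edges over $\Oo(\log n)$ deletions-only structures, following Henzinger and King~\cite{HK97}. An edge passes through $\Oo(\log n)$ of these, and a deletion sends $\Oo(\log n)$ edges back to the start. It was observed in~\cite{HRW15} that the cost per edge of a deletions-only structure therefore matters more than its cost per deletion. We reduce the cost per edge from $\Oo(\log^2n/\log\log n)$ to $\Oo(\log\log\log n)$. To make this possible, we ask these structures only for a small superset of their MSF. Section~\ref{sec:reduction} shows that this is enough, and that all other work can be done in $\Oo(\log n)$ time per insertion.

Section~\ref{sec:listing} solves an unweighted problem, namely to list the edges that get cut when a partition of the vertices is refined. Scanning the smaller side of each split would cost $\Oo(\log n)$ per edge. Using short random walks, we pay a logarithmic price only for the edges that are actually cut.

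Section~\ref{sec:fast} reduces the weighted problem to the unweighted one. The basic operation is to slide an endpoint of an edge along a lighter edge. We first slide the edges onto a small random set of vertices. One more slide then lets us round the weights down so that each vertex sees few distinct values. After that, every expensive operation can be charged to a vertex or to a large group of edges.

\paragraph{Notation}
Logarithms are binary. We put $L=\lceil\log n\rceil$ and $\lambda=\lceil\log L\rceil$, and we assume that $n$ exceeds a suitable constant. All auxiliary graphs have $\Oo(n^2)$ vertices and edges. Expected bounds refer to a fixed sequence of operations. Every substructure uses fresh random bits, and the operations it receives will never depend on these bits.

\section{Reduction to decremental filtering}\label{sec:reduction}
A \emph{filter} is built on a multigraph, possibly with loops, whose edges are given in order of weight. It supports edge deletions, and an edge is \emph{live} until it is deleted. During its construction and during each deletion, the filter may \emph{release} edges. A released edge stays live. The live edges that have not been released are \emph{held}. We require the following.
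\begin{description}
\item[Invariant:] The endpoints of every held edge $e$ are connected by live edges lighter than $e$.
\end{description}
The edges released during the construction are the \emph{leftover} of the filter.

\begin{lemma}\label{lem:reduction}
Suppose that every multigraph with $1\le m\le n^2$ edges and at most $\max\{1,m/64\}$ vertices has a filter such that, in expectation, for any sequence of $d$ deletions,
\begin{enumerate}
\item the leftover has at most $m/4$ edges,
\item the deletions release $\Oo(\rho d+m/L^2)$ edges, and
\item the total time is $\Oo(t_cm+t_rd)$,
\end{enumerate}
where $\rho,t_c,t_r\ge1$ depend only on $n$. Let $1\le b\le L$ be an integer, $B=2^b$, and $t_u=L+t_cL/b$. Then there is a fully-dynamic MSF structure with initialization time $\Oo(n)$, expected amortized insertion time $\Oo(t_u)$, and expected amortized deletion time $\Oo(BL(t_r+\rho t_u))$.
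\end{lemma}
\begin{proof}
After every $n^2$ updates we start over and reinsert the current edges in their original order. This adds at most one insertion per update. We may thus assume that there are $U\le2n^2$ updates, which occur at times $1,\dots,U$. An edge that is deleted and inserted again counts as a new edge.

Add a new vertex and join it to all others by permanent edges that are heavier than all real edges. We maintain the minimum spanning tree $T$ of this graph, whose real edges form the desired MSF. We keep $T$ in a dynamic tree~\cite{ST83}, which determines in $\Oo(L)$ time how an insertion changes $T$.

We also keep an Euler tour of $T$ in a balanced search tree~\cite{HK99}. The tour is a list with one element per vertex and two \emph{arcs} per tree edge, and the arcs between two vertices in the list form a walk between them. Exchanging a tree edge cuts the list at $\Oo(1)$ places, reorders the pieces, and replaces two arcs. We store subtree sizes and parent pointers, and we make the search tree partially persistent~\cite{DSST89}. Each edge records the periods in which it belonged to $T$. An exchange then takes $\Oo(L)$ amortized time. The position of a vertex, or of the arcs of an edge, at any given time can be found in $\Oo(L)$ time.

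\paragraph{Filters on non-tree edges}
To build a filter on a set of $m$ non-tree edges, list their $2m$ endpoints by position in the current tour. Cut this list into \emph{blocks} of $256$ consecutive entries, where the last block may be shorter. The multigraph given to the filter has one vertex per block, so it has $\lceil m/128\rceil\le\max\{1,m/64\}$ vertices. The \emph{span} of a block is the part of this tour between its first and its last entry. For $m=0$ we build an empty filter in constant time.

When an edge $e$ is deleted from the graph, we \emph{visit} every existing filter that was built since $e$ was inserted. If $e$ is live in the filter, we delete it there. If $e$ was a tree edge when the filter was built, then each of its two arcs lies in the span of at most one block. Such a block \emph{dies}, and we delete all its live edges from the filter. Using binary search, a visit takes $\Oo(L)$ time plus $\Oo(1)$ filter deletions. Insertions are not reported to existing filters, even when they change $T$.

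We claim that a held edge $g$ does not belong to the current minimum spanning tree. Let $T_0$ be the tree at the time when the filter of $g$ was built. Let $G_0$ consist of the edges that existed then and have not since been deleted from the graph, and let $T_1$ be the minimum spanning tree of $G_0$. Then $T_0\cap G_0\subseteq T_1$. Suppose that $g\in T_1$, and consider the cut defined by $T_1-g$. Since $g\notin T_0$, no edge of $T_0\cap G_0$ crosses it. Hence every block that has not died lies on one side. By the invariant, some live edge lighter than $g$ crosses the cut. This edge belongs to $G_0$, which contradicts the minimality of $T_1$. So $g\notin T_1$, and the claim follows because the current graph contains $G_0$.

Call a non-tree edge \emph{free} if no filter holds it. When a tree edge is deleted, we first make the visits. By the claim, the replacement edge is now free. We find it by testing every free edge with the dynamic tree.

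\paragraph{Levels}
The filters are rebuilt according to a base-$B$ counter, as in~\cite{BS80}. Every filter has a \emph{level}. After update $t$, let $j$ be maximal such that $B^j$ divides $t$. We discard all filters of level less than $j$. Then, for $i=j,j-1,\dots,0$, we build a new filter of level $i$ on all edges that are free at that moment. There are $\Oo(L/b)$ levels, and each has at most $B$ filters at any time. The filters are kept on a stack in order of construction.

We write a \emph{ticket} for an edge whenever it becomes free for a reason other than its filter being discarded. For $i<j$, the input of the new level $i$ filter is the leftover of the level $i+1$ filter just built. The input of the new level $j$ filter is contained in the union of
\begin{itemize}
\item the leftover of the level $j$ filter built at time $t-B^j$ (empty if $t=B^j$), and
\item the edges with a ticket from the time interval $(t-B^j,t]$.
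\end{itemize}
Indeed, right after that earlier filter was built, every non-tree edge outside its leftover was held at level at least $j$, and no filter of such a level has been discarded since. In the same way, every edge tested as a replacement is in the leftover of the latest level $0$ filter or has a ticket from the current update.

\paragraph{Sorting the input}
A new filter needs its edges sorted by weight and their endpoints sorted by position. We cannot afford a position query for each endpoint. However, $k$ consecutive updates permute the positions of the tour by cutting it into $\Oo(k)$ pieces and shifting each piece, if we let new arcs stand in for removed ones. The \emph{table} of these updates lists the pieces both in their old order and in their new order. The tables of two consecutive time intervals can be composed in linear time, by merging the new order of the first with the old order of the second. A sorted list of positions can be brought up to date in time linear in the list and the table, by distributing it over the pieces and concatenating these in their new order.

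Whenever a dyadic time interval $(a2^i,(a+1)2^i]$ ends, we compute its table, its tickets sorted by weight, and their endpoints sorted by current position. For a single update we do this directly. For a longer interval we combine the data of its two halves in linear time. In total this costs $\Oo(L)$ per update and per ticket.

Each filter stores its leftover in both orders. To get the input of the level $j$ filter, we bring the earlier leftover up to date with the table of the dyadic interval $(t-B^j,t]$ and merge it with the tickets of that interval. We then drop duplicates and edges that are not free. This takes time linear in the leftover, the tickets and $B^j$. The inputs at the lower levels are sublists of this input.

\paragraph{Performance}
Let $Y$ be the number of tickets and $V$ the number of visits. Let $M_i$ and $R_i$ be the total input size and the total leftover size of all level $i$ filters. We have shown that $M_i\le R_{i+1}+R_i+Y$, and $\E[R_i]\le\E[M_i]/4$ by assumption. Thus $\E[M_i]\le\frac13\E[M_{i+1}]+\frac43\E[Y]$, and downward induction gives $\E[M_i]\le2\E[Y]$ for all $i$.

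An insertion writes one ticket. A visit writes $\Oo(1)$ tickets besides those for released edges. Therefore
\[
  \E[Y]\le U+\Oo(\rho V)+\Oo\Bigl(\sum_i\E[M_i]/L^2\Bigr)=U+\Oo(\rho V)+\Oo(\E[Y]/L),
\]
so $\E[Y]=\Oo(U+\rho V)$. The filters take expected time $\Oo(t_c\sum_i\E[M_i]+t_rV)$. All other work takes expected time $\Oo(L(U+V+\E[Y]))$. The expected total is
\begin{equation}\label{eq:total}
  \Oo\bigl(Ut_u+V(t_r+\rho t_u)\bigr).
\end{equation}
Since a deletion makes $\Oo(BL)$ visits and an insertion makes none, the lemma follows.
\end{proof}

Taking $b=\lceil0.4\log\lambda\rceil$ gives the form in which we use the reduction.

\begin{corollary}\label{cor:reduction}
Filters with $t_c=\log\lambda$, $t_r=L\lambda^{3.6}$ and $\rho=\lambda^{1.6}$ yield a fully-dynamic MSF structure with expected amortized time $\Oo(L)$ per insertion and $\Oo(L^2\lambda^4)$ per deletion.
\end{corollary}

\section{A Data Structure for Listing Cut Edges}\label{sec:listing}
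Let $Q$ be a fixed, unweighted, loopless multigraph with $N$ vertices and $M$ edges. We maintain a partition of its vertices, which initially has a single part. An edge is \emph{cut} if its endpoints lie in different parts. The operation $\mathit{split}(X)$ receives a nonempty subset $X$ of a part, containing at most half of that part. It makes $X$ a part of its own and must report the edges that thereby become cut. We will apply this to graphs of large average degree, so a polylogarithmic cost per vertex is acceptable.

\subsection{Centers from random walks}
We give most edges a vertex called its \emph{center}, in such a way that the edges at any one vertex use few centers. A partition \emph{disturbs} an edge if it separates the center of the edge from one of its endpoints. A cut edge that has a center is always disturbed. We want few other edges to be disturbed.

\begin{lemma}\label{lem:centers}
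Given a loopless multigraph with $N$ vertices and $M$ edges, we can compute in expected time $\Oo(M+NL^4)$ a vertex set $Z(v)$ for every vertex $v$, and a center in $Z(u)\cap Z(v)$ for every edge $uv$ for which this intersection is nonempty, such that
\begin{enumerate}
\item $\E|Z(v)|\le24$ for every $v$,
\item every fixed partition that cuts $c$ edges disturbs $\Oo(cL)$ edges in expectation, and
\item the expected number of edges without a center is at most $M/8$.
\end{enumerate}
\end{lemma}

The proof combines four known tools: truncated random walks~\cite{ST13}, correlated sampling with shared thresholds~\cite{KT02}, the entropy method for random walks (see~\cite{BDKY15}), and the counting argument known as Occam's razor~\cite{BEHW87}.

\begin{proof}
We may assume $M\ge1$. Let $s=KNL$ and $\tau=KL$ for a large integer constant $K$. Sample $s$ edges uniformly and independently, with repetition. Let $\delta(v)$ be the degree of $v$ in the sample, and put
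\[
  \pi(v)=2\delta(v)+\lfloor\deg(v)s/M\rfloor+1 .
\]
Then $\sum_v\pi(v)\le7s$ and $\deg(v)\le\pi(v)M/s$. Let $P$ be the transition matrix of the walk that leaves $v$ along each incident sampled edge with probability $1/\pi(v)$ and otherwise stays at $v$. Since $\pi(v)P(v,u)$ is symmetric in $u$ and $v$, the measure $\pi$ is stationary.

Choose $\ell$ uniformly from $\{0,\dots,\tau-1\}$ and write $p_v=P^\ell(v,\cdot)$. For every vertex $z$, independently choose a threshold $\theta_z$ uniformly from $\{i/(24N):1\le i\le N\}$. We compute sets that satisfy
\begin{equation}\label{eq:labels}
  \{z:p_v(z)\ge2\theta_z\}\subseteq Z(v)\subseteq\{z:p_v(z)\ge\theta_z\}.
\end{equation}
For each $z$, let $f_0$ be the indicator vector of $z$ and let $f_{i+1}=Pf_i$, except that every entry of every $f_i$ is rounded down to a multiple of $\theta_z/\tau$. This needs only integer arithmetic. There are at most $\tau$ roundings up to $f_\ell$, and $P$ does not increase the maximum norm. Hence $p_v(z)-\theta_z\le f_\ell(v)\le p_v(z)$. We put $z$ into $Z(v)$ if $f_\ell(v)\ge\theta_z$, which gives~\eqref{eq:labels}.

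By stationarity, $\sum_v\pi(v)f_i(v)\le\pi(z)$. So the support of $f_i$ has $\pi$-measure at most $\pi(z)\tau/\theta_z$, and $f_{i+1}$ can be computed in time $\Oo(\pi(z)\tau/\theta_z)$. As $\E[1/\theta_z]=\Oo(L)$, the expected time for all $z$ is $\Oo(s\tau^2L)=\Oo(NL^4)$.

Given the sample and $\ell$, we have $\Pr[z\in Z(v)]\le24p_v(z)$. This proves the first property. It also shows that the centers can be found in expected time $\Oo(M)$ by intersecting sorted lists.

For the second property, note that a disturbed edge has an endpoint $v$ for which $Z(v)$ is not contained in the part of $v$. Given the sample and $\ell$, the probability of this event is at most $24$ times the probability that an $\ell$-step walk from $v$ uses a cut edge. Let $c'$ be the number of sampled cut edges. If the walk starts from the measure $\pi$, each step moves mass $2c'$ across cut edges. The expected number of disturbed edges is therefore at most $24(M/s)\cdot2\tau\,\E[c']=48\tau c$.

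For the third property, we first consider the sampled edges. Write $\Ent$ for entropy and $\KL$ for relative entropy, both in nats, and $\TV$ for total variation distance. Let $\Phi_i=\sum_v\pi(v)\Ent(P^i(v,\cdot))$, so that $0\le\Phi_i\le7s\ln N$. The distribution $P^{i+1}(v,\cdot)$ is the mixture of the distributions $P^i(u,\cdot)$ with coefficients $P(v,u)$. Together with stationarity, this gives
\[
  \Phi_{i+1}-\Phi_i=\sum_v\sum_u\pi(v)P(v,u)\,\KL\bigl(P^i(u,\cdot)\,\big\|\,P^{i+1}(v,\cdot)\bigr).
\]
Since $\pi(v)P(v,v)\ge\delta(v)$, we can assign to each sampled edge $uv$ one unit of the term $(v,u)$ and one unit of the term $(v,v)$. By Pinsker's inequality $\KL\ge2\TV^2$ and the triangle inequality, these two units sum to at least $\TV(P^i(u,\cdot),P^i(v,\cdot))^2$. Summing over $i<\tau$, we see that the average of $\TV(p_u,p_v)^2$ over $\ell$ and the sampled edges is at most $7\ln N/\tau$. For large $K$, the expected fraction of sampled edges with $\TV(p_u,p_v)>1/2$ is thus at most $1/100$.

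Now suppose that $\TV(p_u,p_v)\le1/2$. Then the numbers $\mu_z=\min\{p_u(z),p_v(z)\}$ sum to at least $1/2$. By~\eqref{eq:labels}, we have $z\in Z(u)\cap Z(v)$ whenever $\theta_z\le\mu_z/2$. These events are independent, and they have probabilities at least $\min\{1,12\mu_z-1/N\}$. None of them occurs with probability at most $e^{-5}<1/100$. So the expected fraction of sampled edges without a center is at most $2/100$.

It remains to pass from the sample to all edges. By Markov's inequality, $\sum_v|Z(v)|\le2400N$ with probability at least $99/100$. There are at most $(N^2+1)^{2400N}=e^{\Oo(NL)}$ set systems of this total size. Fix one of them. By Hoeffding's inequality, the probability that the fraction of all edges without a center exceeds the fraction in the sample by more than $1/100$ is at most $e^{-2s/10^4}$. For large $K$, the probability that this happens for any of the set systems is at most $1/100$. Altogether, the expected fraction of edges without a center is at most $5/100<1/8$.
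\end{proof}

\subsection{Handling splits}
Every part has a \emph{depth}. The initial part has depth $0$. When $X$ is split off from a part of depth $k$, it gets depth $k+1$, and the rest of the part keeps depth $k$. Depths are at most $\log N$. Let $A=\Oo(\lambda)$ be the least nonnegative integer with $2^A>\log N$.

Each unreported edge either is \emph{loose} or belongs to one of the \emph{tiers} $0,\dots,A$. An edge in a tier has a center and is not disturbed by the current partition. Each vertex keeps a list of its loose edges and a list of its edges in each tier.

To \emph{label} a part $X$ at tier $i$, we apply Lemma~\ref{lem:centers} to the vertices of $X$ and the loose edges between them. The edges that get a center move to tier $i$. For each pair $(v,z)$ with $z\in Z(v)$ we create a \emph{link}, which is stored at both $v$ and $z$. It lists the edges at $v$ that currently have center $z$ by virtue of this labeling. To \emph{rebuild $X$ from tier $a$}, we make all its edges in tiers $0,\dots,a$ loose, and then label $X$ at tiers $a,a-1,\dots,0$ in turn.

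Initially all edges are loose, and we rebuild the whole vertex set from tier $A$. The operation $\mathit{split}(X)$ has three steps.
\begin{enumerate}
\item Inspect the links stored at vertices of $X$. If a link has exactly one end in $X$, make its edges loose. We call this a \emph{demotion} of these edges.
\item Scan the loose edges at vertices of $X$. Report and discard those that leave $X$.
\item Rebuild $X$ from tier $a$, where $2^a$ is the largest power of two dividing the depth of $X$.
\end{enumerate}
Step~1 demotes exactly the edges that have become disturbed. Hence step~2 finds all newly cut edges.

\paragraph{Performance}
The times and places of the rebuilds depend only on the splits. This is what allows us to apply the second property of Lemma~\ref{lem:centers}.

\begin{lemma}\label{lem:listing}
A fixed sequence of splits that cuts $c$ edges in total is processed in expected time $\Oo(M+NL^5+cL\lambda^2)$, including initialization.
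\end{lemma}
\begin{proof}
The split-off sets that contain a given vertex have depths $1,2,3,\dots$. So a vertex takes part in $\Oo(L)$ labelings, and the vertex terms of Lemma~\ref{lem:centers} sum to $\Oo(NL^5)$. There are $\Oo(NL)$ links in expectation, and each is inspected $\Oo(L)$ times. An edge scanned in step~2 is either reported or given to a labeling in step~3. It remains to bound the number $Y$ of demotions and the total number $M_i$ of edges given to labelings at tier $i$.

Say that a part is \emph{governed} by the latest labeling at each tier that was applied to a superset of it. Every part is governed by $A+1$ labelings, and the centers of its edges come from these. For a labeling $\mathcal L$, consider the splits of parts governed by $\mathcal L$. Let $\Pi_{\mathcal L}$ be the partition of the vertex set of $\mathcal L$ that they produce, and let $c_{\mathcal L}$ be the number of edges that they report. Both are determined by the sequence of splits, and $\sum_{\mathcal L}c_{\mathcal L}=(A+1)c$. An edge is demoted from $\mathcal L$ at most once, and only if $\Pi_{\mathcal L}$ disturbs it. Whatever the input of $\mathcal L$ is, $\Pi_{\mathcal L}$ cuts at most $c_{\mathcal L}$ of its edges. Lemma~\ref{lem:centers} therefore gives $\E[Y]=\Oo(cL\lambda)$.

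Let $R_i$ be the total number of edges left without a center by labelings at tier $i$. Then $\E[R_i]\le\E[M_i]/8$. Tier $A$ is labeled only once, so $M_A=M$. We claim that $M_i\le2R_{i+1}+Y$ for $i<A$.

The labelings at tier $i$ that follow a labeling at tier $i+1$ in the same rebuild contribute $R_{i+1}$. Any other labeling at tier $i$ is applied to a set $X$ whose depth $k$ is an odd multiple of $2^i$. Let $X'\supseteq X$ be the set that was split off with depth $k-2^i$, or the whole vertex set if $k=2^i$. Then $X'$ was labeled at tier $i+1$, and no tier above $i$ has been rebuilt on a superset of $X$ since. Thus every input edge was either left without a center by that labeling of $X'$, or demoted in the period between the two labelings. For a fixed edge and a fixed $i$, different sets $X$ give different sets $X'$ and disjoint periods. This proves the claim.

It follows that $\E[M_i]\le\E[M_{i+1}]/4+\E[Y]$. Hence $\sum_i\E[M_i]=\Oo(M+\lambda\,\E[Y])=\Oo(M+cL\lambda^2)$.
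\end{proof}

\section{Faster Data Structure for Dynamic MSF}\label{sec:fast}
We now construct the filters required by Corollary~\ref{cor:reduction}.

\subsection{Sliding edges}
A \emph{sliding step} on a multigraph $H$ gives each edge $e$ at most two lighter edges as \emph{parents}. We call $e$ a \emph{child} of each of its parents. The step treats $e$ in one of three ways.
\begin{itemize}
\item It \emph{releases} $e$, and $e$ has no parents.
\item It \emph{settles} $e$. This is allowed if $e$ is a loop or is parallel to a parent.
\item It \emph{keeps} $e$. Each endpoint of $e$ then stays in place or moves to the other end of a parent incident to that endpoint.
\end{itemize}
The kept edges, with their new endpoints and their old weights, form a multigraph $H'$.

Suppose that we have a filter for $H'$. When an edge $f$ is deleted from $H$, we release those of its children that are held. We also delete $f$ and its children from $H'$, insofar as they are live there. Whatever the filter for $H'$ releases, we release as well.

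\begin{lemma}\label{lem:slide}
This procedure is a filter for $H$.
\end{lemma}
\begin{proof}
If an edge $f$ is live in $H'$, then $f$ and its parents are live in $H$. So its new endpoints are connected in $H$ by live edges no heavier than $f$. Now let $e$ be held in $H$. All its parents are live, which suffices if $e$ is settled. If $e$ is kept, then it is held in $H'$. Its new endpoints are thus connected by lighter live edges in $H'$, and hence also in $H$. Its parents connect them to its old endpoints.
\end{proof}

\subsection{Reducing the number of vertices}
We use random contraction with doubly exponentially decreasing sampling rates. This is familiar from the spanners of Biswas et al.~\cite{BDGMN21}, which build on those of Baswana and Sen~\cite{BS07}. As in randomized Gaussian elimination~\cite{KS16}, the edges of a removed vertex are spread over its neighbors, so that few edges depend on any one edge.

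A \emph{round with parameter $k$} is the following sliding step. We settle all loops. In each class of parallel edges, we settle every edge except the lightest, and its parent is the next lighter edge of the class. The \emph{remaining} edges form a simple graph. Each vertex now \emph{survives} independently with probability $1/k$. If $u$ does not survive, a remaining edge $uv$ is a \emph{pivot} of $u$ when $v$ survives. For each remaining edge $e$ and each non-surviving endpoint $u$ of $e$, we move this endpoint along the heaviest pivot of $u$ that is lighter than $e$. That pivot becomes a parent of $e$. If a required pivot does not exist, we release $e$ instead. The vertices of $H'$ are the survivors. With stable bucket sorting, a round takes linear time.

\begin{lemma}\label{lem:round}
A round with parameter $k$ on a multigraph with $\nu$ vertices leaves $\nu/k$ vertices and releases at most $k\nu$ edges in expectation. Every edge has at most one settled child and, in expectation, at most two kept children.
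\end{lemma}
\begin{proof}
List the remaining edges at a vertex $u$ by weight. Their other endpoints are distinct, so they survive independently. The edges released on account of $u$ are those up to and including the first pivot, and their expected number is at most $k$. An edge $uv$ is a pivot of $u$ with probability at most $1/k$. In that case, its children at $u$ are among the subsequent edges up to and including the next pivot, and their expected number is again at most $k$. So each of the two endpoints contributes at most one kept child in expectation. The other statements are immediate.
\end{proof}

\subsection{Dealing with dense graphs}
Next we give a filter that is efficient when there are few vertices.

\begin{lemma}\label{lem:dense}
Every multigraph with $\nu$ vertices and at most $m$ edges has a filter with the following expected bounds for any $d$ deletions. The leftover has $\Oo(\nu L^7+m/L^4)$ edges, the deletions release $\Oo(d+\nu L^7)$ edges, and the total time is $\Oo(m+\nu L^9+dL\lambda^2)$.
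\end{lemma}

The rest of this subsection proves the lemma. Put $\Gamma=2^{6\lambda}=\Theta(L^6)$. We replace the weights by their ranks, which lie in a range $[0,2^h)$ with $2^h\le2m$.

\paragraph{Windows}
We begin with one deterministic sliding step. Loops are settled and then ignored. A dyadic subinterval of $[0,2^h)$ is \emph{crowded} for a vertex $u$ if it contains the ranks of more than $\Gamma$ edges at $u$. The \emph{windows} of $u$ are the maximal dyadic intervals that are not crowded for $u$. They partition $[0,2^h)$. A \emph{point} is a pair $(u,W)$ where $W$ is a window of $u$. The windows of $u$ are the leaves of a binary tree whose inner nodes are the crowded intervals, and there are at most $(h+1)\deg(u)/\Gamma$ of those. The number of points is therefore
\[
  N=\Oo(\n u+mL/\Gamma)=\Oo(\nu+m/L^5).
\]

The rank of an edge $e$ lies in one window of each endpoint, and these two windows are nested. Let $W(e)$ be the larger one. Call the endpoint that it belongs to the \emph{anchor} of $e$, breaking ties arbitrarily, and call the other endpoint the \emph{tail}. We group the edges by the pair consisting of the tail and $W(e)$. Since $W(e)$ contains a window of the tail, there are at most $(h+1)N$ groups.

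We release the lightest edge of each group. Every other edge gets the next lighter edge of its group as its parent. If the two edges have the same anchor, the child is settled. Otherwise it is kept, and its tail moves to the anchor of its parent. This step releases $\Oo(NL)$ edges, and every edge has at most one child. Using binary search for the windows and bucket sorting for the groups, it takes $\Oo(m+NL)$ time.

After the step, $W(e)$ is a window of \emph{both} endpoints of every kept edge $e=uv$. We may thus view $e$ as joining the points $(u,W(e))$ and $(v,W(e))$. Let $Q$ be the resulting multigraph on the points. A point $(u,W)$ has degree at most $2\Gamma$ in $Q$, because at most $\Gamma$ edges with rank in $W$ have anchor $u$, and each of them has at most one child.

By Lemma~\ref{lem:slide}, it now suffices to give a filter for the kept edges, which undergo $d'\le2d$ deletions. The graph $Q$ itself stays fixed under these deletions.

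\paragraph{Classes}
We sample each kept edge independently with probability $1/\Gamma$. Let $S_a$ be the graph on the $\nu$ vertices that is formed by the live sampled edges of rank less than $a$. Two points $(u,W)$ and $(v,W)$ with the same window are in the same \emph{class} if $u$ and $v$ are connected in $S_{\min W}$. Classes can only split over time. We release a live edge as soon as its two points are in different classes. The filter invariant holds because all edges of $S_{\min W(e)}$ are lighter than $e$.

\begin{lemma}\label{lem:count}
After $d'$ deletions, the expected number of edges of $Q$ that join different classes is at most $d'+\Oo(\nu\Gamma L)$.
\end{lemma}
\begin{proof}
There are $d'$ deleted edges, so it is enough to count the live ones. First consider the live edges $e$ whose endpoints are not connected in $S_{\rank(e)}$. Whether $e$ is such an edge depends only on which lighter edges are sampled, and the sampled edges of this kind form a forest. So their expected number is at most $\nu\Gamma$. This is the sampling argument of Karger, Klein and Tarjan~\cite{KKT95}.

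Every other live edge $e$ between different classes has endpoints that are connected in $S_{\rank(e)}$ but not in $S_{\min W}$, where $W=W(e)$. Let $u$ be the endpoint with the smaller component in $S_{\min W}$. The component of $u$ in $S_{1+\max W}$ is at least twice as large. Since the windows of $u$ are disjoint, at most $\log\nu$ of them can have this doubling property. Each such window accounts for at most $2\Gamma$ edges.
\end{proof}

\paragraph{Maintaining the classes}
We find the initial classes by one union-find sweep over the ranks. We also draw a random order of the points, and we call the first point of each class its \emph{leader}, as in~\cite{Coh97}. Every other point $(u,W)$ has a \emph{probe}. This is an auxiliary edge of weight $\min W-\frac12$ from $u$ to the vertex of its leader. Ties between probes are broken in a fixed way. We maintain an MSF of the live sampled edges and the probes with the deterministic structure of Holm et al.~\cite{HLT01}. This takes $\Oo(L^4)$ amortized time per update and per vertex, also in the presence of parallel edges.

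When a sampled edge is deleted, we delete it from this structure. Then, as long as the forest contains a probe, we delete that probe and mark its point. A point that is still in the class of its leader is never marked, since its probe is the heaviest edge on a cycle whose other edges are sampled edges. Conversely, when the process stops, the endpoints of every remaining probe are joined in the forest by lighter edges, and these are all sampled edges. So the marked points are exactly those that have been separated from their leaders.

One deletion splits a class into at most two. Hence the marked points of a class form one new class, and we give it a leader and new probes.

The classes do not depend on the random order. When the class of a point shrinks from size $k$ to size $k'$, its leader changes with probability $1-k'/k\le\sum_{i=k'+1}^k1/i$. So a point is marked $\Oo(L)$ times in expectation. The expected time for maintaining the classes is $\Oo(d'+(NL+m/\Gamma)L^4)$.

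\paragraph{Finding the edges to release}
We apply the structure of Section~\ref{sec:listing} to $Q$, with the classes as parts. At the start, we split off all classes but one, in order of increasing size. Later, whenever a class splits, we split off the smaller of the two new classes. It can be listed in time proportional to the number of marked points of the old class. We release every reported edge that is live.

By Lemmas~\ref{lem:listing} and~\ref{lem:count}, this takes expected time $\Oo(m+NL^5+(d+\nu L^7)L\lambda^2)$. Since $NL^5=\Oo(\nu L^5+m)$, the total time is as claimed in Lemma~\ref{lem:dense}. The leftover consists of $\Oo(NL)=\Oo(\nu L+m/L^4)$ edges from the sliding step and, in expectation, $\Oo(\nu L^7)$ edges between the initial classes. The deletions release at most $d$ children and, in expectation, $\Oo(d+\nu L^7)$ edges between classes. This completes the proof of Lemma~\ref{lem:dense}.

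\subsection{Performance}
Let $H$ be a multigraph with $m$ edges and at most $\max\{1,m/64\}$ vertices. If it has only one vertex, all its edges are loops, and we can hold them all. Otherwise, put $r=\lceil\log(9\lambda)\rceil$. For $i=0,\dots,r-1$ we perform a round with parameter $k_i=2^{2^i+1}$, and we apply Lemma~\ref{lem:dense} to the resulting multigraph. By Lemma~\ref{lem:slide}, this gives a filter for $H$.

Let $\nu_i$ be the number of vertices after $i$ rounds. By Lemma~\ref{lem:round} and induction,
\[
  \E[\nu_i]\le m/2^{2^i+i+5}.
\]
Round $i$ therefore releases at most $k_i\E[\nu_i]\le m/2^{i+4}$ edges in expectation, which sums to at most $m/8$. Moreover, $\E[\nu_r]\le m/2^{9\lambda}\le m/L^9$. So Lemma~\ref{lem:dense} adds $\Oo(m/L^2)$ edges to the leftover, and its expected size is at most $m/4$.

Now consider $d$ deletions from $H$. The deletions passed to a round do not depend on its random choices. By Lemma~\ref{lem:round}, each of them causes at most three releases in that round and at most three deletions in the next multigraph, in expectation. Hence the expected number of deletions and releases over all rounds is $\Oo(3^rd)=\Oo(\lambda^{1.6}d)$, as $\log3<1.6$. Together with Lemma~\ref{lem:dense}, the deletions release $\Oo(\lambda^{1.6}d+m/L^2)$ edges, and the total time is $\Oo(m\log\lambda+dL\lambda^{3.6})$, both in expectation. These are the bounds required by Corollary~\ref{cor:reduction}.

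Finally, we count the visits of Section~\ref{sec:reduction} more closely. With our parameters, $\lambda^{0.4}\le B=\Oo(\lambda^{0.4})$, and by~\eqref{eq:total} each visit is charged $\Oo(L\lambda^{3.6})$. Suppose that an edge is deleted $\Delta$ updates after its insertion. Restarts do not increase $\Delta$, since they preserve the order of insertion. The levels $j$ with $B^{j/2-10}\le\Delta$ account for $\Oo(B\log(2\Delta))$ visits.

Call the visits to all other levels \emph{high}. A level $j$ filter receives a high visit only from an edge that was inserted fewer than $B^{j/2-10}$ updates before the filter was built, with $1\le\Delta<B^{j/2-10}$. So it receives at most $B^{j/2-10}$ high visits. At most $U/B^j$ filters are built at level $j$, so there are $\Oo(U/B^{10})=\Oo(U/\lambda^4)$ high visits in all. They cost $\Oo(L)$ per update. We have proved our main result.

\begin{theorem}\label{thm:main}
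There is a Las Vegas data structure for the fully-dynamic minimum spanning forest problem which, after $\Oo(n)$ initialization time, supports insertions in $\Oo(\log n)$ and deletions in $\Oo(\log^2n\,(\log\log n)^4)$ expected amortized time. More precisely, the deletion of an edge inserted $\Delta$ updates earlier is charged
\[
  \Oo\bigl(\log n\cdot\log(2\min\{\Delta,n\})\cdot(\log\log n)^4\bigr).
\]
\end{theorem}

\begin{thebibliography}{99}
\small
\bibitem{AKLPRT23} A.~Aamand, A.~Karczmarz, J.~\L\k{a}cki, N.~Parotsidis, P.~M.~R. Rasmussen, and M.~Thorup, \emph{Optimal decremental connectivity in non-sparse graphs}, ICALP 2023; arXiv:2111.09376.
\bibitem{BS07} S.~Baswana and S.~Sen, \emph{A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs}, Random Structures Algorithms 30 (2007).
\bibitem{BDKY15} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015).
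\bibitem{BS80} J.~L. Bentley and J.~B. Saxe, \emph{Decomposable searching problems I: Static-to-dynamic transformation}, J. Algorithms 1 (1980).
\bibitem{BB26} L.~Bicsi and A.~Bud\u{a}u, \emph{Incremental minimum spanning trees on a napkin}, arXiv:2611.05713, 2026.
\bibitem{BDGMN21} A.~S. Biswas, M.~Dory, M.~Ghaffari, S.~Mitrovi\'c, and Y.~Nazari, \emph{Massively parallel algorithms for distance approximation and spanners}, SPAA 2021; arXiv:2003.01254.
\bibitem{BEHW87} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth, \emph{Occam's razor}, Inform. Process. Lett. 24 (1987).
\bibitem{Coh97} E.~Cohen, \emph{Size-estimation framework with applications to transitive closure and reachability}, J. Comput. System Sci. 55 (1997).
\bibitem{DSST89} J.~R. Driscoll, N.~Sarnak, D.~D. Sleator, and R.~E. Tarjan, \emph{Making data structures persistent}, J. Comput. System Sci. 38 (1989).
\bibitem{Epp94} D.~Eppstein, \emph{Offline algorithms for dynamic minimum spanning tree problems}, J. Algorithms 17 (1994).
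\bibitem{EGIN97} D.~Eppstein, Z.~Galil, G.~F. Italiano, and A.~Nissenzweig, \emph{Sparsification: a technique for speeding up dynamic graph algorithms}, J. ACM 44 (1997).
\bibitem{Fre85} G.~N. Frederickson, \emph{Data structures for on-line updating of minimum spanning trees, with applications}, SIAM J. Comput. 14 (1985).
\bibitem{HK97} M.~R. Henzinger and V.~King, \emph{Fully dynamic 2-edge connectivity algorithm in polylogarithmic time per operation}, SRC Technical Note 1997-004, 1997.
\bibitem{HK99} M.~R. Henzinger and V.~King, \emph{Randomized fully dynamic graph algorithms with polylogarithmic time per operation}, J. ACM 46 (1999).
\bibitem{HK01} M.~R. Henzinger and V.~King, \emph{Maintaining minimum spanning forests in dynamic graphs}, SIAM J. Comput. 31 (2001).
\bibitem{HLT01} J.~Holm, K.~de~Lichtenberg, and M.~Thorup, \emph{Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity}, J. ACM 48 (2001).
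\bibitem{HRW15} J.~Holm, E.~Rotenberg, and C.~Wulff-Nilsen, \emph{Faster fully-dynamic minimum spanning forest}, ESA 2015, 742--753; arXiv:1407.6832.
\bibitem{HHKPT23} S.-E. Huang, D.~Huang, T.~Kopelowitz, S.~Pettie, and M.~Thorup, \emph{Fully dynamic connectivity in $O(\log n(\log\log n)^2)$ amortized expected time}, TheoretiCS 2 (2023).
\bibitem{KKT95} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan, \emph{A randomized linear-time algorithm to find minimum spanning trees}, J. ACM 42 (1995).
\bibitem{KT02} J.~Kleinberg and \'E.~Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields}, J. ACM 49 (2002).
\bibitem{KS16} R.~Kyng and S.~Sachdeva, \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple}, FOCS 2016.
\bibitem{MPY26} S.~Meierhans, M.~Probst~Gutenberg, and Y.-C. Yeh, \emph{Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time}, arXiv:2610.00491, 2026.
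\bibitem{NSW17} D.~Nanongkai, T.~Saranurak, and C.~Wulff-Nilsen, \emph{Dynamic minimum spanning forest with subpolynomial worst-case update time}, FOCS 2017.
\bibitem{PD06} M.~P\u{a}tra\c{s}cu and E.~D. Demaine, \emph{Logarithmic lower bounds in the cell-probe model}, SIAM J. Comput. 35 (2006).
\bibitem{ST83} D.~D. Sleator and R.~E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983).
\bibitem{ST13} D.~A. Spielman and S.-H. Teng, \emph{A local clustering algorithm for massive graphs and its application to nearly linear time graph partitioning}, SIAM J. Comput. 42 (2013).
\bibitem{Tho99} M.~Thorup, \emph{Decremental dynamic connectivity}, J. Algorithms 33 (1999).
\bibitem{WN17} C.~Wulff-Nilsen, \emph{Fully-dynamic minimum spanning forest with improved worst-case update time}, STOC 2017.
\end{thebibliography}

\end{document}
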